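\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools,esint,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ve}{\varepsilon}
\newcommand{\be}{\bar\varepsilon}
\newcommand{\sss}{\mathsf{Stop}}
\newcommand{\edge}{\mathsf{Edge}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\spt}{spt}

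\title[Carleson's conjecture without Ahlfors regularity]{Quantitative Carleson's conjecture without Ahlfors regularity, and in any codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that an averaged Carleson condition on Carleson's coefficients characterises the two-sided corkscrew open sets with Ahlfors regular boundary. Regularity, a hypothesis in the theorem of Casey, Tolsa and Villa, becomes a conclusion. This follows from a bound of optimal order: for any two disjoint Borel sets, the points of the unit ball where the $\ve^2$ integral is at most $M$ have $n$-dimensional measure at most $Ce^{CM}$. The method works in every codimension, where it also characterises rectifiability and uniform rectifiability.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The purpose of this article is to remove the assumption of Ahlfors regularity from the quantitative form of Carleson's $\ve^2$ conjecture proved in \cite{CTV25}, and to extend the theory to higher codimension.

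Carleson's coefficient $\ve(x,r)$ measures how far a planar Jordan curve is from cutting the circle $S(x,r)=\partial B(x,r)$ into two half circles. Up to a set of zero length, the curve has a tangent exactly where $\int_0^1\ve(x,r)^2\,dr/r<\infty$. Necessity goes back to \cite{BCGJ89}. Sufficiency was Carleson's conjecture, proved by Jaye, Tolsa and Villa \cite{JTV21}.

Fleschler, Tolsa and Villa \cite{FTV23,FTV24} treated higher dimensions by means of two coefficients. For disjoint Borel sets $\Omega_1,\Omega_2\subset\R^{n+1}$, the first is
\[
\ve_n(x,r)=\frac1{r^n}\inf_H\HH^n\Big(S(x,r)\cap\big[(H\setminus\Omega_1)\cup(H^-\setminus\Omega_2)\big]\Big),
\]
where $H$ runs over the open half-spaces with $x\in\partial H$, and $H^-=\R^{n+1}\setminus\overline H$. The second, defined for open sets, is
\[
a(x,r)=\min\{1,\alpha_1+\alpha_2-2\}.
\]
Here $\alpha_i\ge0$, and $\alpha_i(\alpha_i+n-1)$ is the first Dirichlet eigenvalue of $\Omega_i\cap S(x,r)$ rescaled to the unit sphere. By \cite{FTV24},
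\begin{equation}\label{e:ve-a}
\ve_n(x,r)^2\lesssim a(x,r).
\end{equation}
Casey, Tolsa and Villa then obtained a counterpart of the strong geometric lemma of David and Semmes. We abbreviate Ahlfors--David $n$-regular to $n$-ADR; the standard terminology is recalled in Section \ref{s:prelim}.

\begin{theorem}[{\cite[Theorem 1.3]{CTV25}}]\label{t:CTV}
Let $\Omega_1,\Omega_2\subset\R^{n+1}$ be open and disjoint, and assume that $\partial\Omega_1\cup\partial\Omega_2$ is the support of an $n$-ADR measure $\mu$. The two sets are complementary and satisfy the two-sided corkscrew condition if and only if
\begin{equation}\label{e:CTV}
\int_B\int_0^{r(B)}\ve_n(x,r)^2\,\frac{dr}r\,d\mu(x)\le C_1\,r(B)^n
\end{equation}
for some $C_1$ and all balls $B$ centered on $\spt\mu$. The same is true with $a$ in place of $\ve_n^2$.
\end{theorem}

Our first result says that the coefficients detect Ahlfors regularity by themselves.

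\begin{theorem}\label{t:main}
Let $\Omega_1,\Omega_2\subset\R^{n+1}$ be disjoint non-empty open sets, $\Sigma=\partial\Omega_1\cup\partial\Omega_2$ and $\sigma=\HH^n|_\Sigma$. Let $B$ range over the balls centered on $\Sigma$ with $r(B)<\diam\Sigma$. The following are equivalent.
\begin{enumerate}
\item $\Sigma$ is $n$-ADR, and $\Omega_1,\Omega_2$ are complementary two-sided corkscrew open sets.
\item There is $M$ such that every $B$ satisfies $0<\sigma(B)<\infty$ and
\[
\int_B\int_0^{r(B)}\ve_n(x,r)^2\,\frac{dr}r\,d\sigma(x)\le M\sigma(B).
\]
\item Condition \textup{(2)} holds with $a$ in place of $\ve_n^2$.
\item There are $M,\theta>0$ such that, for every $B$, the set
\[
F_B=\Big\{x\in B\cap\Sigma:\int_0^{r(B)}\ve_n(x,r)^2\,\frac{dr}r\le M\Big\}
\]
is non-empty and $\sigma(F_B)\ge\theta\sigma(B)$.
\end{enumerate}
Moreover, \textup{(4)} implies $C^{-1}e^{-CM}\le\sigma(B)/r(B)^n\le C\theta^{-1}e^{CM}$, with $C=C(n)$.
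\end{theorem}

When $\Sigma$ is $n$-ADR, (2) is the same as \eqref{e:CTV}. In general $\sigma(B)$ is the correct normalisation: with $r(B)^n$ instead, upper regularity still follows but lower regularity does not (Remark \ref{r:normalisation}).

\subsection{Definition of $\ve_f$: a coefficient in any codimension}
The main problem left open in \cite{CTV25} is to find an $\ve$ coefficient, and the corresponding theorems, in higher codimension. A pair of complementary sets is a map into $\bS^0=\{\pm1\}$, and a pair of half-spaces is the sign of an affine function. This suggests using maps into $\bS^{k-1}$ in codimension $k$.

Let $0<n<d$ be integers and $k=d-n$. Let $\PP$ be the set of linear maps $P:\R^d\to\R^k$ with $PP^*=I$. Thus $\ker P$ is an $n$-plane and $|Pz|=\dist(z,\ker P)$. Put $G(w)=w/|w|$, and let $G(0)$ be a fixed unit vector. For a Borel map $f:\R^d\to\R^k$ with $|f|\le1$, define
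\begin{gather*}
\ve_f(x,r)=\inf_{P\in\PP}\fint_{S(x,r)}\big|f(z)-G(P(z-x))\big|\,d\HH^{d-1}(z),\\
\EE_f(x,r)^2=\int_0^r\ve_f(x,t)^2\,\frac{dt}t .
\end{gather*}
If $k=1$ and $f=\chi_{\Omega_1}-\chi_{\Omega_2}$, then $\ve_n\le\HH^n(\bS^n)\,\ve_f\le2\ve_n$. So the statements below apply in particular to $\ve_n$, for arbitrary disjoint Borel sets.

\begin{theorem}\label{t:measure}
There is $C=C(d)$ such that, for every $f$ as above, every ball $B\subset\R^d$ and every $M\ge0$,
\[
\HH^n\big(\{x\in B:\EE_f(x,r(B))^2\le M\}\big)\le Ce^{CM}r(B)^n.
\]
\end{theorem}

The exponential growth cannot be improved, either here or in the upper bound of Theorem \ref{t:main} (Remark \ref{r:sharp}). The model for this estimate is the exponential length bound of Bishop and Jones \cite{BJ94} for $\beta$-numbers in the plane. For $\ve_n$, the closest earlier result is \cite[Theorem A*]{FTV23}. It concerns a measure with $n$-growth and substantial mass on whose support the square function is small, and it places most of that measure on a Lipschitz graph.

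We also obtain quantitative and qualitative forms of the conjecture in every codimension.

\begin{theorem}\label{t:codim}
Let $0<n<d$ and $k=d-n$.
\begin{enumerate}[\upshape(a)]
\item An $n$-ADR measure $\mu$ in $\R^d$ is uniformly $n$-rectifiable if and only if there are a Borel map $f:\R^d\to\bS^{k-1}$ and a constant $C_1$ such that
\[
\int_B\int_0^{r(B)}\ve_f(x,r)^2\,\frac{dr}r\,d\mu(x)\le C_1\,r(B)^n
\]
for all balls $B$ centered on $\spt\mu$.
\item A Borel set $E\subset\R^d$ is $n$-rectifiable if and only if there is a Borel map $f:\R^d\to\bS^{k-1}$ such that $\EE_f(x,1)<\infty$ for $\HH^n$-a.e.\ $x\in E$.
\end{enumerate}
In both ``if'' parts it is enough that $|f|\le1$.
\end{theorem}

For $k=1$, the ``if'' part of (b) is \cite[Theorem A]{FTV23}. Part (a) goes beyond Theorem \ref{t:CTV} already for $k=1$, since the sets need not be open and $\spt\mu$ need not be their boundary.

\subsection{A pointwise estimate}
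The best half-space for $\ve_n(x,r)$ may rotate arbitrarily with $r$, as it does at the center of a double spiral. In \cite{JTV21,FTV23} this difficulty is overcome by compactness. We replace compactness with a linear inequality. Write
\[
\be(x,r)=\frac d{r^d}\int_0^r\ve_f(x,t)\,t^{d-1}\,dt .
\]

\begin{theorem}\label{t:plane}
There are $A,C\ge1$, depending only on $d$, such that for every $f$, every $x\in\R^d$ and every $r>0$ there is an $n$-plane $L$ with
\[
\dist(y,L)\le Cr\,\be(y,Ar)\qquad\text{for all }y\in\bar B(x,r).
\]
\end{theorem}

This has a consequence for higher regularity as well.

\begin{corollary}\label{c:holder}
Let $\Omega_1,\Omega_2\subset\R^{n+1}$ be open and disjoint, and let $0<\alpha<1$. If $\ve_n(x,r)\le C_1r^\alpha$ for all $x\in\partial\Omega_1\cup\partial\Omega_2$ and $0<r\le r_0$, then $\partial\Omega_1=\partial\Omega_2$ is a $C^{1,\alpha}$ hypersurface.
\end{corollary}

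Tolsa and Wang \cite{TW26} proved this for bounded open sets with $n$-ADR boundary. Casey, Engelstein and Toro \cite{CET26} obtained $C^{1,\beta}$ regularity, for some $\beta>0$ and without Ahlfors regularity, from the decay of a stronger spectral coefficient. They asked whether the decay of $\ve_n$ suffices, and the corollary shows that it does.

\subsection{An open question}
We have no analogue of the spectral coefficient $a$ for $k\ge2$. It would be interesting to find one that detects true tangents, as $a$ does in \cite{FTV23}. The coefficient $\ve_f$, like $\ve_n$, ignores null sets.

\subsection{Structure of the article and ideas of the proofs}
Section \ref{s:prelim} contains notation and the results that we quote. Theorem \ref{t:plane} is proved in Section \ref{s:plane}. If $\be(y,1)$ is small, then $f$ is almost odd about $y$. Two point reflections compose to a translation, so differences of such points give almost periods of $f$. Averaging over the parallelepiped spanned by these periods turns them into directions of almost invariance, and there cannot be $n+1$ independent ones. Point symmetry has been used before in this subject, in the local symmetry condition of \cite{DS91} and in the auxiliary coefficients of \cite{FTV23}.

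In Section \ref{s:measure} we prove Theorem \ref{t:measure}. For small $M$ we follow the scheme of Naber and Valtorta \cite{NV17}, which Allen, Kriventsov and Neumayer \cite{AKN22} applied to the Alt--Caffarelli--Friedman formula. Large $M$ requires an additional stopping time argument. Theorem \ref{t:main} and Corollary \ref{c:holder} are deduced in Section \ref{s:cork}. The new implication in Theorem \ref{t:main} is $(4)\Rightarrow(1)$; we take $(1)\Rightarrow(3)$ from \cite{CTV25}. Theorem \ref{t:codim} is proved in Section \ref{s:codim}.

\section{Preliminaries}\label{s:prelim}

\subsection{Basic notation}
Unless we say otherwise, constants, including those implicit in $\lesssim$ and $\approx$, depend only on $d$. Balls $B(x,r)$ are open, $r(B)$ is the radius of $B$, and $|E|$ is Lebesgue measure. Planes are affine, and a $0$-plane is a point. We write $\Pi_W$ for the orthogonal projection onto a subspace $W$, and $\|\cdot\|$ for the operator norm. Throughout, $f:\R^d\to\R^k$ is Borel and $|f|\le1$.

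\subsection{Regularity, rectifiability, corkscrews}
A measure $\mu$ is $n$-ADR if $\mu(B(x,r))$ is uniformly comparable to $r^n$ for $x\in\spt\mu$ and $0<r<\diam\spt\mu$. A closed set $\Sigma$ is $n$-ADR if this holds for $\HH^n|_\Sigma$ and all $x\in\Sigma$, $0<r<\diam\Sigma$. An $n$-ADR measure is uniformly $n$-rectifiable if a fixed proportion of each such ball lies in the image of an $n$-dimensional ball of radius $r$ under a map with uniformly bounded Lipschitz constant. A set is $n$-rectifiable if $\HH^n$-almost all of it is covered by countably many Lipschitz $n$-graphs.

Two open sets are complementary if each is the complement of the closure of the other. They are two-sided corkscrew open sets if there is $c>0$ such that each ball $B$ centered on their boundary $\Sigma$, with $r(B)<\diam\Sigma$, contains a ball of radius $c\,r(B)$ in each of them.

\subsection{The $\beta$ coefficients}
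For a Radon measure $\mu$, let
\[
\beta_\mu(x,r)^2=\inf_L\frac1{r^n}\int_{B(x,r)}\Big(\frac{\dist(y,L)}r\Big)^2d\mu(y),
\]
where $L$ runs over all $n$-planes. We use three known theorems.

\begin{theorem}[\cite{DS91}]\label{t:DS}
An $n$-ADR measure $\mu$ is uniformly $n$-rectifiable if and only if $\int_B\int_0^{r(B)}\beta_\mu(x,r)^2\frac{dr}r\,d\mu(x)\le C_1r(B)^n$ for some $C_1$ and all balls $B$ centered on $\spt\mu$.
\end{theorem}

\begin{theorem}[{\cite[Corollary 1.3]{AT15}}]\label{t:AT}
Let $E$ be Borel with $\HH^n(E)<\infty$, and let $\mu=\HH^n|_E$. If $\int_0^1\beta_\mu(x,r)^2\frac{dr}r<\infty$ for $\mu$-a.e.\ $x$, then $E$ is $n$-rectifiable.
\end{theorem}

\begin{theorem}[{\cite[Theorem 3.4]{NV17}, \cite[Theorem 1.1]{Mi16}}]\label{t:NV}
There are $\eta_0,C_0>0$ with the following property. Let $B(x_j,r_j)$ be disjoint balls with $x_j\in B(y,t)$ and $r_j\le t$, and let $\nu=\sum_jr_j^n\delta_{x_j}$. If
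\[
\int_{B(w,r)}\int_0^r\beta_\nu(x,s)^2\,\frac{ds}s\,d\nu(x)\le\eta_0r^n\quad\text{whenever }B(w,r)\subset B(y,2t),
\]
then $\sum_jr_j^n\le C_0t^n$.
\end{theorem}

\subsection{Square functions}
We will use repeatedly that
\begin{equation}\label{e:G}
\begin{aligned}
&|G(w)-G(w')|\le2|w-w'|/|w|,\\
&G(w)=G(w')\quad\text{if $k=1$ and $|w-w'|<|w|$.}
\end{aligned}
\end{equation}

\begin{lemma}\label{l:frames}
\textup{(a)} For $P,P'\in\PP$ and $t>0$,
\[
\fint_{S(0,t)}|G(Pz)-G(P'z)|\,d\HH^{d-1}(z)\approx\|P-P'\|.
\]
\textup{(b)} Let $W$ be an $n$-dimensional subspace. For each $P\in\PP$ there is $P'\in\PP$, a Borel function of $P$, with $\ker P'=W$ and $\|P-P'\|\le2\|P\Pi_W\|$.
\end{lemma}

\begin{proof}
(a) Take $t=1$. The upper bound follows from \eqref{e:G}, since $1/|Pz|$ is integrable on the sphere when $k\ge2$. For the lower bound, note that by symmetry $\fint G(Pz)\otimes z=cP$ with $c=c(d,k)>0$.

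(b) Let $\theta=\|P\Pi_W\|$. If $\theta=1$, any fixed $P'$ with kernel $W$ will do. Otherwise put $N=P\Pi_{W^\perp}$, so that $NN^*=I-(P\Pi_W)(P\Pi_W)^*$, and take $P'=(NN^*)^{-1/2}N$. Then $\|P-N\|=\theta$ and $\|P'-N\|=\|I-(NN^*)^{1/2}\|\le\theta^2$.
\end{proof}

A \emph{twisted model} is a map $g(z)=G(P_{|z|}z)$, where $t\mapsto P_t\in\PP$ is Borel. By Lemma \ref{l:frames}(a), the infimum defining $\ve_f$ may be taken over a countable dense subset of $\PP$. Hence $\ve_f$ is Borel and almost minimisers can be chosen measurably. Polar coordinates then give
\begin{equation}\label{e:twisted}
\be(x,r)=\inf_{g\text{ twisted}}\fint_{B(0,1)}|f(x+rz)-g(z)|\,dz .
\end{equation}
In particular $\be$ is continuous and $\be\le2$. Twisted models are odd almost everywhere, so
\begin{equation}\label{e:odd}
\fint_{B(x,r)}|f(z)+f(2x-z)|\,dz\le2\be(x,r),\qquad\Big|\fint_{B(x,r)}f\Big|\le\be(x,r).
\end{equation}
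By Lemma \ref{l:frames}(a), every rotation $O$ satisfies
\begin{equation}\label{e:rot}
\int_{B(0,1)}|f(Oz)-f(z)|\,dz\lesssim\|O-I\|+\be(0,1).
\end{equation}
Finally, put $J(x;s,r)=\int_s^r\be(x,t)^2\,dt/t$. Since $t^d\be(x,t)$ is non-decreasing, and by Jensen's inequality and Fubini,
\begin{equation}\label{e:J}
\be(x,r)^2\lesssim J(x;r,2r),\qquad J(x;0,r)\le\EE_f(x,r)^2 .
\end{equation}

\section{A direct bound of $\beta$-type coefficients in terms of $\ve_f$}\label{s:plane}

Theorem \ref{t:plane} is part (i) of the next proposition, with $s=s_0$, $A=1/s_0$ and $R=Ar$. Part (ii) will be needed in Section \ref{s:measure}.

\begin{proposition}\label{p:dich}
There is $s_0=s_0(d)\in(0,1)$ such that the following holds for $0<s\le s_0$, $R>0$ and every closed ball $B$ of radius $sR$.
\begin{enumerate}[\upshape(i)]
\item There is an $n$-plane $L$ such that
\begin{equation}\label{e:plane}
\dist(y,L)\le s^{-d-1}R\,\be(y,R)\qquad\text{for all }y\in B.
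\end{equation}
\item If no $(n-1)$-plane satisfies \eqref{e:plane}, there are $x_0\in B$ and $P\in\PP$ with
\[
\int_{B(x_0,R/8)}|f(z)-G(P(z-x_0))|\,dz\lesssim\sqrt s\,R^d .
\]
\end{enumerate}
\end{proposition}

Let $x_0$ minimise $\be(\cdot,R)$ on $B$. By translation and scaling we assume that $x_0=0$ and $R=1$, and we write $\be(y)=\be(y,1)$. Thus $|y|\le2s$ and $\be(0)\le\be(y)$ for $y\in B$.

\begin{lemma}\label{l:inv}
Let $1\le j\le d$, and suppose that no $(j-1)$-plane satisfies \eqref{e:plane}. If $s_0$ is small enough, then $\be(0)\le s$, and there are a $j$-dimensional subspace $W$ and a continuous map $F:W^\perp\to\R^k$ such that
\[
\int_{B(0,1/4)}|f(z)-F(\Pi_{W^\perp}z)|\,dz\lesssim\sqrt s .
\]
\end{lemma}

We first deduce the proposition.

\begin{proof}[Proof of Proposition \ref{p:dich}]
Suppose that the lemma applies for some $j$. Write $z=z'+z''$ with $z'\in W$ and $z''\in W^\perp$. By \eqref{e:twisted} there is a twisted model with
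\begin{equation}\label{e:gF}
\int_{B(0,1/4)}|G(P_{|z|}z)-F(z'')|\,dz\lesssim\sqrt s .
\end{equation}
The reflection $T=I-2\Pi_W$ preserves $|z|$ and $z''$, and $P_t-P_tT=2P_t\Pi_W$. So Lemma \ref{l:frames}(a) and \eqref{e:gF} give
\begin{equation}\label{e:kill}
\int_0^{1/4}\|P_t\Pi_W\|\,t^{d-1}dt\lesssim\int_{B(0,1/4)}|G(P_{|z|}z)-G(P_{|z|}Tz)|\,dz\lesssim\sqrt s .
\end{equation}

If (i) fails, take $j=n+1$. Then $W$ meets the $k$-dimensional space $(\ker P_t)^\perp$ non-trivially, so $\|P_t\Pi_W\|=1$ for every $t$. This contradicts \eqref{e:kill} when $s_0$ is small.

For (ii), take $j=n$. By Lemma \ref{l:frames} and \eqref{e:kill}, estimate \eqref{e:gF} remains true with $P_t$ replaced by some $P_t'\in\PP$ with kernel $W$. For fixed $|z''|<1/8$, the image of $dz'$ under $z'\mapsto t=|z|$ has density $c_n\,t(t^2-|z''|^2)^{(n-2)/2}$. This is comparable to $1$ for $3/16<t<1/4$. Hence
\[
\int_{3/16}^{1/4}\int_{|z''|<1/8}|G(P'_tz'')-F(z'')|\,dz''\,dt\lesssim\sqrt s .
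\]
Choose $t$ for which the inner integral is $\lesssim\sqrt s$. Then $P=P'_t$ satisfies (ii), by the estimate in Lemma \ref{l:inv}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:inv}]
\emph{Step 1: choice of points.} Put $H=s^{-d-1}$. By compactness of the Grassmannian, there is $\tau>0$ such that no $(j-1)$-dimensional subspace $L$ satisfies $\dist(y,L)\le H(\be(y)+\tau)$ on all of $B$. No constant below depends on $\tau$. Let
\[
w(y)=\frac y{\be(y)+\tau}.
\]
Choose $y_1,\dots,y_j\in B$ successively, so that $w_i=w(y_i)$ maximises the distance to $\operatorname{span}(w_1,\dots,w_{i-1})$. Call this distance $h_i$. Then $h_1\ge\dots\ge h_j>H$. In particular,
\begin{equation}\label{e:y1}
\be(0)\le\be(y_1)<|y_1|/H\le s .
\end{equation}
Let $W$ be the span of the $w_i$, and let $q_1,\dots,q_j$ be their Gram--Schmidt orthonormalisation. By maximality,
\begin{equation}\label{e:GS}
w_l=h_lq_l+\sum_{i<l}a_{il}q_i,\qquad|a_{il}|\le h_i .
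\end{equation}

\emph{Step 2: almost periods.} Write $\omega(v,\rho)=\int_{B(0,\rho)}|f(z+v)-f(z)|\,dz$ and $v_i=2y_i$, so that $|v_i|\le4s$. We have
\[
f(z+v_i)-f(z)=\big[f(2y_i+z)+f(-z)\big]-\big[f(-z)+f(z)\big].
\]
Since $B(0,1/2)\subset B(y_i,1)$, \eqref{e:odd} yields
\begin{equation}\label{e:period}
\omega(v_i,1/2)\lesssim\be(y_i)+\be(0)\le2\be(y_i).
\end{equation}

\emph{Step 3: every short vector is an almost period.} We claim that
\begin{equation}\label{e:short}
\omega(v,1/4)\lesssim\sqrt s\qquad\text{whenever }|v|\le(4d+1)s .
\end{equation}
Choose a positive integer $N$ so that $p=Nv_1$ has length between $1/100$ and $1/50$. By telescoping, \eqref{e:period} and \eqref{e:y1},
\[
\omega(p,2/5)\le N\omega(v_1,1/2)\lesssim N|y_1|/H\le s .
\]
Given a rotation $O$, compare $f(O(z+p))$ successively with $f(z+p)$, $f(z)$ and $f(Oz)$. By \eqref{e:rot} we get
\begin{equation}\label{e:Op}
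\omega(Op,2/5)\lesssim\|O-I\|+s .
\end{equation}
Write $v=\lambda p+\lambda'|p|q$, where $q\perp p$ is a unit vector and $|\lambda|,|\lambda'|\lesssim s$. Let $O_\theta$ be the rotation by the angle $\theta$ in the plane of $p$ and $q$. Then
\[
O_\theta p-O_{-\theta}p=2\sin\theta\,|p|q,\qquad p+p-O_\varphi p-O_{-\varphi}p=2(1-\cos\varphi)p .
\]
So $v$ is a sum of six vectors $\pm Op$ with $\|O-I\|\lesssim\sqrt s$. The partial sums have length at most $6/50<2/5-1/4$. Thus \eqref{e:short} follows from \eqref{e:Op} by telescoping.

\emph{Step 4: averaging.} Let $\phi$ be a smooth probability density supported in $B(0,s)$ with $\phi\lesssim s^{-d}$. Define the box spline average
\[
u(z)=\int_{[0,1]^j}(f*\phi)(z+t_1v_1+\dots+t_jv_j)\,dt .
\]
By \eqref{e:short}, $\int_{B(0,1/4)}|f-u|\lesssim\sqrt s$. Integrating in $t_i$ shows that $\partial_{v_i}u(z)=Du(z)v_i$ is an average of values of $(f(\cdot+v_i)-f)*\phi$ at points within $4ds$ of $z$. So \eqref{e:period} gives, on $B(0,1/4)$,
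\[
|\partial_{v_i}u|\lesssim s^{-d}\,\be(y_i),\qquad\text{and hence}\qquad|\partial_{w_i}u|\lesssim s^{-d}.
\]
By \eqref{e:GS}, $h_l|\partial_{q_l}u|\le|\partial_{w_l}u|+\sum_{i<l}h_i|\partial_{q_i}u|$. Induction on $l$ gives $h_l|\partial_{q_l}u|\lesssim s^{-d}$. Therefore $|\partial_{q_l}u|\lesssim s^{-d}/H=s$ on $B(0,1/4)$ for all $l\le j$. It follows that $|u(z)-u(\Pi_{W^\perp}z)|\lesssim s$ on this ball, and we take $F=u|_{W^\perp}$.
\end{proof}

We will need Theorem \ref{t:plane} for the Lipschitz minorant
\[
b(x,r)=\inf_{y\in\R^d}\Big(\be(y,r)+\frac{|x-y|}r\Big)\le\be(x,r).
\]
Let $L$ be the plane given by the theorem for $\bar B(x,2r)$, and let $z\in B(x,r)$. For every $y\in\R^d$ we have $\dist(z,L)\lesssim r\be(y,2Ar)+|z-y|$. Indeed, if $y\in\bar B(x,2r)$ this is the triangle inequality, and otherwise $\dist(z,L)\lesssim r\le|z-y|$. So $\dist(z,L)\lesssim r\,b(z,2Ar)$, and every Radon measure $\mu$ satisfies
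\begin{equation}\label{e:beta}
\beta_\mu(x,r)^2\lesssim\frac1{r^n}\int_{B(x,r)}b(z,2Ar)^2\,d\mu(z).
\end{equation}

\section{From square function estimates to measure bounds}\label{s:measure}

In this section we prove Theorem \ref{t:measure}.

\subsection{Small square function}

\begin{lemma}\label{l:pack}
There is $\delta_0=\delta_0(d)\in(0,1)$ with the following property. Let $B(x_j,r_j)$ be disjoint balls, centered in a ball of radius $R$, such that $r_j\le R$ and $\int_{r_j}^Rb(x_j,t)^2\frac{dt}t\le\delta_0$. Then $\sum_jr_j^n\lesssim R^n$.
\end{lemma}

\begin{proof}
We use the induction on scales of \cite{NV17}. We may assume that the family is finite. Put $\mu_t=\sum_{r_j\le t}r_j^n\delta_{x_j}$. We claim that
\begin{equation}\label{e:ind}
\mu_t(B(y,t))\le C_0t^n\qquad\text{for all $y\in\R^d$ and $t\le R/(4A)$.}
\end{equation}
This implies the lemma by covering, because only boundedly many of the balls have $r_j>R/(4A)$.

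The claim is trivial for $t<\min r_j$. Assume it for all radii up to $t/2$. Treating separately the balls with $r_j\le s/8$ and the boundedly many others, we get
\[
\mu_s(B(y,s))\le C_2s^n\qquad\text{for all $y$ and all $s\le4t$,}
\]
with $C_2=C_2(d)$. Fix $y$, let $\nu=\mu_t|_{B(y,t)}$, and let $x_j\in\spt\nu$. We have $\beta_\nu(x_j,s)=0$ unless $B(x_j,s)$ contains a second center. In that case, by disjointness, all the centers in $B(x_j,s)$ belong to balls of radius at most $s$. So \eqref{e:beta} gives
\[
\beta_\nu(x_j,s)^2\lesssim\chi_{\{r_j\le s\}}\,s^{-n}\int_{B(x_j,s)}b(z,2As)^2\,d\mu_s(z).
\]
For $r\le2t$ we have $2Ar\le R$, and by Fubini
\begin{align*}
\int_{B(w,r)}\int_0^r\beta_\nu(x,s)^2\frac{ds}s\,d\nu(x)
&\lesssim C_2\int_0^r\int_{B(w,2r)}b(z,2As)^2\,d\mu_s(z)\frac{ds}s\\
&\le C_2\,\delta_0\,\mu_r(B(w,2r))\lesssim C_2^2\,\delta_0\,r^n .
\end{align*}
If $\delta_0$ is small, Theorem \ref{t:NV} gives \eqref{e:ind} for $t$.
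\end{proof}

\subsection{The stopping cubes}
In the rest of this section, cubes are half-open Euclidean cubes with sides parallel to the axes, and $\ell(Q)$ is the side length. Let $Q_0=[0,1)^d$ and $\delta=\delta_0/4$. Let $\sss$ be the family of maximal dyadic cubes $Q\subset Q_0$ such that
\begin{equation}\label{e:stop}
J(x;\ell(Q),1)>\delta\qquad\text{for all }x\in3Q .
\end{equation}
Note that $Q_0\notin\sss$. For $Q\in\sss$ put $r_Q=2\ell(Q)\le1$. The parent of $Q$ fails \eqref{e:stop}, so there is $x_Q\in7Q\cap3Q_0$ with
\begin{equation}\label{e:xQ}
J(x_Q;r_Q,1)\le\delta .
\end{equation}
If $Q,Q'\in\sss$ and $2Q$ meets $2Q'$, then $\ell(Q')>\ell(Q)/16$. Otherwise $x_{Q'}$ would lie in $3Q$ and contradict \eqref{e:stop}. Hence each $2Q$ meets boundedly many others, and $\sss$ splits into boundedly many subfamilies in which the cubes $2Q$ are disjoint.

Let $Z=Q_0\setminus\bigcup_{Q\in\sss}Q$. By continuity of $\be$, we have $J(x;0,1)\le\delta$ for $x\in Z$. Lemma \ref{l:pack}, applied to maximal separated subsets of $Z$, gives
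\begin{equation}\label{e:Z}
\HH^n(Z)\lesssim1 .
\end{equation}

We do not bound $\sum_{Q\in\sss}\ell(Q)^n$: it diverges even when $f$ is a model $G\circ P$ whose singular plane crosses $Q_0$. Instead we sort the cubes by the depth at which $\be$ becomes small again. Let $m(Q)$ be the least integer $m\ge5$ such that
\begin{equation}\label{e:mQ}
\be(y,2^{-m}\ell(Q))\le1/4\qquad\text{for some }y\in Q,
\end{equation}
with $m(Q)=\infty$ if there is none. Put $\sss_m=\{Q\in\sss:m(Q)=m\}$.

\begin{lemma}\label{l:stop}
For $5\le m<\infty$ we have $\sum_{Q\in\sss_m}\ell(Q)^n\le2^{C_3m}$, with $C_3=C_3(d)$.
\end{lemma}

We postpone the proof to the next subsection.

\begin{proof}[Proof of Theorem \ref{t:measure}]
Let
\[
\Phi(M)=\sup\ \ell(Q)^{-n}\,\HH^n\big(\{x\in Q:J(x;0,\ell(Q))\le M\}\big),
\]
where the supremum is over all $f$ and all cubes $Q$. By scaling it suffices to consider $Q=Q_0$. Note that $\Phi(M)=0$ for $M<0$.

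Let $x\in Q\in\sss_m$. Then $\be(x,2^{-i}\ell(Q))>1/4$ for $5\le i<m$. If $m=\infty$, \eqref{e:J} gives $J(x;0,1)=\infty$. If $m<\infty$, \eqref{e:J} and \eqref{e:stop} give
\[
J(x;2^{-m}\ell(Q),1)\ge\delta+c(m-5)\ge c_1m
\]
with $c_1=c_1(d)>0$. Split each $Q\in\sss_m$ into $2^{md}$ cubes of side $2^{-m}\ell(Q)$. By \eqref{e:Z} and Lemma \ref{l:stop},
\[
\Phi(M)\le C_4+\sum_{m\ge5}2^{(C_3+k)m}\,\Phi(M-c_1m).
\]
Choose $\Lambda$ so that $\sum_{m\ge5}2^{(C_3+k)m}e^{-\Lambda c_1m}\le1/2$. Induction on the integer part of $M/c_1$ gives $\Phi(M)\le2C_4e^{\Lambda M}$. To finish, cover $B$ by $2^d$ cubes of side $r(B)$ and use \eqref{e:J}.
\end{proof}

\subsection{The main estimate}
\begin{proof}[Proof of Lemma \ref{l:stop}]
We will choose a large constant $K\ge10d$ and then a small constant $\kappa\le s_0$, both depending only on $d$. Put
\[
s=\kappa2^{-2md},\qquad R_Q=16K\ell(Q).
\]
Call $Q\in\sss_m$ \emph{thin} if, for every $x\in B(x_Q,2r_Q)$, some $(n-1)$-plane satisfies \eqref{e:plane} with $R=R_Q$ and $B=\bar B(x,sR_Q)$. Otherwise call $Q$ \emph{flat}.

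\emph{Step 1: flat cubes.} Let $Q$ be flat, $\ell=\ell(Q)$ and $t=2^{-m}\ell$. Proposition \ref{p:dich}(ii) gives a map $g(z)=G(P(z-x_0))$ with $|x_0-x_Q|\le4\ell+sR_Q\le K\ell$, and so
\begin{equation}\label{e:flat}
\int_{B(x_Q,K\ell)}|f-g|\le\tau t^d,\qquad\text{where }\tau=CK^d\sqrt\kappa .
\end{equation}
Let $L=x_0+\ker P$, and let $y\in Q$ be as in \eqref{e:mQ}. Suppose that $\dist(y,L)\ge8t$. By \eqref{e:G}, $g$ is then within $1/4$ of a fixed unit vector on $B(y,t)$. So \eqref{e:odd} and \eqref{e:flat} give $\be(y,t)\ge3/4-C\tau$, which is false for small $\tau$. Hence there is $y_Q\in L$ with $|y-y_Q|<8t\le\ell/4$. In particular $B(y_Q,\ell/4)\subset2Q$ and $|y_Q-x_Q|\le5\sqrt d\,\ell$.

Since $g(z)=G(P(z-y_Q))$, \eqref{e:flat} gives $b(y_Q,r)\lesssim\tau(\ell/r)^d$ for $\ell/4\le r\le K\ell/2$. For larger $r$ we use $b(y_Q,r)\le\be(x_Q,r)+5\sqrt d\,\ell/r$ and \eqref{e:xQ}. Altogether,
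\[
\int_{\ell/4}^1b(y_Q,r)^2\,\frac{dr}r\le C\tau^2+2\delta+CK^{-2}\le\delta_0,
\]
if $K$ is large and then $\kappa$ is small. The balls $B(y_Q,\ell(Q)/4)$ form boundedly many disjoint families. Lemma \ref{l:pack} therefore gives $\sum_{Q\text{ flat}}\ell(Q)^n\lesssim1$.

\emph{Step 2: a subfamily of the thin cubes.} Let $\cF$ be a finite family of thin cubes, listed by non-decreasing size, and put $B_Q=B(x_Q,r_Q)$. We build $\cS\subset\cF$ by going through the list. A cube $Q$ is put in $\cS$ if and only if the earlier cubes $T\in\cS$ with $B_T\cap B_Q\ne\varnothing$ satisfy $\sum r_T^n<r_Q^n$. Thus every $Q\in\cF$ satisfies
\begin{equation}\label{e:lower}
\sum_{T\in\cS(Q)}r_T^n\ge r_Q^n,\quad\text{where }\cS(Q)=\{T\in\cS:r_T\le r_Q,\ B_T\cap B_Q\ne\varnothing\}.
\end{equation}
On the other hand, for all $x\in\R^d$ and $0<r\le1$,
\begin{equation}\label{e:upper}
\sum_{T\in\cS:\ x_T\in B(x,r),\ r_T\le r}r_T^n\lesssim r^n .
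\end{equation}
To see this, go through the cubes in this sum from last to first, and keep a cube if its ball misses the balls already kept. By \eqref{e:xQ} and Lemma \ref{l:pack}, the kept cubes contribute $\lesssim r^n$. The ball of each discarded cube meets the ball of a later kept cube $Q$. Since $Q\in\cS$, the discarded cubes attached to $Q$ contribute less than $r_Q^n$. This proves \eqref{e:upper}. In particular $\sum_{T\in\cS}r_T^n\lesssim1$.

\emph{Step 3: packing of the thin cubes.} For $Q\in\cF$ put $\rho_Q=s^{d+1}R_Q$, which is at most $1$ for small $\kappa$, and
\[
X_Q=\{x\in B(x_Q,2r_Q):\be(x,R_Q)\le s^{2d+2}\}.
\]
Cover $B(x_Q,2r_Q)$ by at most $Cs^{-d}$ balls of radius $sR_Q$ centered in it. In each of them $X_Q$ lies within $\rho_Q$ of an $(n-1)$-plane, because $Q$ is thin. So $X_Q$ is covered by $Cs^{-d}s^{-d(n-1)}$ balls of radius $\rho_Q$. By \eqref{e:upper},
\[
\sum_{T\in\cS:\ x_T\in X_Q,\ r_T\le\rho_Q}r_T^n\le Cs^{-dn}\rho_Q^n=C(sR_Q)^n\le\tfrac12r_Q^n,
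\]
if $\kappa$ is small. Every $T\in\cS(Q)$ has $x_T\in B(x_Q,2r_Q)$. So by \eqref{e:lower}, $r_Q^n\le2\sum r_T^n$, where the sum is over those $T\in\cS(Q)$ for which
\begin{equation}\label{e:alt}
r_T>\rho_Q\qquad\text{or}\qquad\be(x_T,R_Q)>s^{2d+2}.
\end{equation}

Now fix $T\in\cS$. There are boundedly many $Q$ of each size with $T\in\cS(Q)$, and all of them have $r_Q\ge r_T$. The first alternative in \eqref{e:alt} allows at most $C\log(1/s)$ sizes. The second allows at most $Cs^{-4d-4}$ sizes with $2R_Q\le1$, by \eqref{e:J} and \eqref{e:xQ} for $T$. Only boundedly many sizes have $2R_Q>1$. Consequently
\[
\sum_{Q\in\cF}r_Q^n\lesssim s^{-4d-4}\sum_{T\in\cS}r_T^n\lesssim s^{-4d-4}.
\]
Since $\cF$ was arbitrary and $s=\kappa2^{-2md}$, the lemma follows.
\end{proof}

\begin{remark}\label{r:sharp}
Let $\lambda>0$ be small. For $z=(z',z'')\in\R^n\times\R^k$ put $f(z)=G(z''-p(z''))$, where $p(z'')$ is a point of $\lambda\Z^k$ nearest to $z''$. On $\R^n\times\lambda\Z^k$ we have $\ve_f(x,t)=0$ for $t<\lambda/2$, so $\EE_f(x,1)^2\le M:=4\log(2/\lambda)$. This set has measure $\approx\lambda^{-k}\approx e^{kM/4}$ in the unit ball. So the growth in Theorem \ref{t:measure} is optimal, up to the value of $C$.

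Similarly, take an odd number $N\ge3$ of parallel hyperplanes at unit spacing in $\R^{n+1}$. Assign the complementary components alternately to $\Omega_1$ and $\Omega_2$. On $\Sigma$, $\ve_n(x,t)$ vanishes for $t<1$ and is $\lesssim\min(1,N/t)$. So Theorem \ref{t:main}(4) holds with $\theta=1$ and $M\approx\log N$, while $\sigma(B(x,N))/N^n\approx N$.
\end{remark}

\section{From measure bounds to regularity and corkscrews}\label{s:cork}

In this section $d=n+1$ and $f=\chi_{\Omega_1}-\chi_{\Omega_2}$. A twisted model takes each of the values $\pm1$ on half of the ball. So \eqref{e:twisted} gives
\begin{equation}\label{e:quarter}
\be(x,t)\le\tfrac14\quad\Longrightarrow\quad|\Omega_i\cap B(x,t)|\ge\tfrac14|B(x,t)|\quad\text{for }i=1,2 .
\end{equation}
We use the following standard facts; see \cite[Chapter 3]{AFP00}. If $V$ is open and $\HH^n|_{\partial V}$ is locally finite, then $V$ has locally finite perimeter. Its perimeter measure is at most $\HH^n|_{\partial V}$, and is carried by points where $V$ has density $1/2$. The perimeter in a ball $B$ is at least $c\min(|B\cap V|,|B\setminus V|)^{n/(n+1)}$.

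\begin{proof}[Proof of Theorem \ref{t:main}]
The implication $(1)\Rightarrow(3)$ follows from Theorem \ref{t:CTV}, $(3)\Rightarrow(2)$ from \eqref{e:ve-a}, and $(2)\Rightarrow(4)$ from Chebyshev's inequality. Assume (4), and let $B$ be a ball as in the statement, of radius $r$.

By Theorem \ref{t:measure},
\[
\sigma(B)\le\theta^{-1}\sigma(F_B)\le C\theta^{-1}e^{CM}r^n .
\]
For the lower bound, take $x\in F_{\frac14B}$. Since $J(x;0,r/4)\lesssim M$, there is $t$ with $C^{-1}e^{-CM}r\le t\le r/4$ and $\be(x,t)\le1/4$. By \eqref{e:quarter} and the relative isoperimetric inequality,
\[
\sigma(B)\ge\HH^n(\partial\Omega_1\cap B(x,t))\gtrsim t^n .
\]
So $\Sigma$ is $n$-ADR, with the stated bounds.

The rest follows \cite[Section 3]{CTV25}. By regularity, the points of $B(x,t)$ within $\eta t$ of $\Sigma$ have volume at most $C(n,M,\theta)\,\eta t^{n+1}$. For small $\eta$, \eqref{e:quarter} then shows that each set $\Omega_i\cap B$ contains a ball of radius $\eta t$. This is the corkscrew condition. It also shows that $\partial\Omega_1=\partial\Omega_2=\Sigma$.

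It remains to see that $V=\R^{n+1}\setminus(\overline{\Omega_1}\cup\overline{\Omega_2})$ is empty. By (4), the set $N=\{x\in\Sigma:\EE_f(x,1)=\infty\}$ has no $\sigma$-density point, so $\sigma(N)=0$. Suppose that $V\ne\varnothing$. Since $\partial V\subset\Sigma$, the facts above show that $V$ has density $1/2$ on a set of positive $\sigma$-measure. As $f=0$ on $V$, \eqref{e:twisted} gives $\liminf_{t\to0}\be(x,t)\ge1/2$ on that set. So that set is contained in $N$, a contradiction.
\end{proof}

\begin{remark}\label{r:normalisation}
By Theorem \ref{t:measure} with $M=1$, every Borel set $E$ satisfies
\[
\HH^n(E\cap B)\le Cr(B)^n+\int_{E\cap B}\EE_f(x,r(B))^2\,d\HH^n(x).
\]
So \eqref{e:CTV} with $\mu=\sigma$ implies upper regularity with no further hypothesis. It implies neither lower regularity nor corkscrews. Indeed, let $\Omega_1=\bigcup_{j\ge3}B(2^{-j}e_1,4^{-j})$ and $\Omega_2=\R^{n+1}\setminus\overline{\Omega_1}$. On the $j$-th sphere $\ve_n(x,t)\lesssim\min(1,4^jt)$, and summing over $j$ gives \eqref{e:CTV}. Both properties fail at the origin.
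\end{remark}

\begin{proof}[Proof of Corollary \ref{c:holder}]
Here constants may depend on $C_1$. Let $x\in\Sigma=\partial\Omega_1\cup\partial\Omega_2$ and let $r$ be small. By Theorem \ref{t:plane}, $\Sigma\cap B(x,2r)$ lies in a slab of width $Cr^{1+\alpha}$ around a hyperplane $L$, which we may take through $x$. The rest of $B(x,2r)$ has two components, both disjoint from $\Sigma$. By \eqref{e:quarter}, each $\Omega_i$ meets one of them, and therefore contains it. Hence $x\in\partial\Omega_1\cap\partial\Omega_2$, and every segment joining the two components meets $\Sigma$. So every point of $L\cap B(x,r)$ is within $Cr^{1+\alpha}$ of $\Sigma$.

By \cite[Proposition 9.1]{DKT01}, a closed set that is bilaterally approximated by hyperplanes with error $Cr^{1+\alpha}$, at all its points and all small scales $r$, is a $C^{1,\alpha}$ hypersurface.
\end{proof}

\section{Uniform rectifiability in any codimension}\label{s:codim}

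This section contains the proof of Theorem \ref{t:codim}.

\subsection{From $\ve_f$ to rectifiability}
Suppose that $\mu(B(y,t))\le C_\mu t^n$ for all $y$ and all $t\le r$. By \eqref{e:beta}, Fubini and \eqref{e:J},
\begin{equation}\label{e:betaE}
\int_{B(x,r)}\int_0^r\beta_\mu(y,t)^2\,\frac{dt}t\,d\mu(y)\lesssim C_\mu\int_{B(x,2r)}\EE_f(y,2Ar)^2\,d\mu(y).
\end{equation}
With Theorem \ref{t:DS}, this proves the ``if'' part of (a).

For (b), let $E_M=\{x\in B(0,M):\EE_f(x,1)^2\le M\}$ and $\mu=\HH^n|_{E_M}$. By Theorem \ref{t:measure}, $\mu$ is finite and satisfies the growth condition for $t\le1$. By \eqref{e:betaE} with $r=1/(2A)$ and Theorem \ref{t:AT}, $E_M$ is $n$-rectifiable. Letting $M\to\infty$ proves the ``if'' part of (b).

\subsection{Dyadic lattices and frames}
Now let $\mu$ be uniformly $n$-rectifiable and $E=\spt\mu$. Constants may depend on $\mu$ from here on. We may assume that $E$ is unbounded. Otherwise we add to $\mu$ the measure $\HH^n$ on an $n$-plane meeting $E$, which preserves regularity and uniform rectifiability.

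Let $\DD$ be the David--Semmes lattice of $\mu$; see \cite[Part I, Chapter 3]{DS93}. It consists of nested Borel partitions of $E$ into cubes $Q$ of side length $\ell(Q)=2^{-j}$, $j\in\Z$, with $\diam Q\le\ell(Q)$ and $\mu(Q)\approx\ell(Q)^n$. Fix a point $x_Q\in Q$, and let $\widehat Q$ be the parent of $Q$. We write $Q'\sim Q$ if $\ell(Q')=\ell(Q)$ and $\dist(Q,Q')\le2\ell(Q)$. Let $\edge(T)$ be the family of cubes $Q\subset T$ for which some $Q'\sim Q$ is not contained in $T$. The small boundaries property of the lattice gives $\eta>0$ such that
\begin{equation}\label{e:edge}
\sum_{Q\in\edge(T)}\Big(\frac{\ell(T)}{\ell(Q)}\Big)^\eta\mu(Q)\lesssim\mu(T).
\end{equation}

Put $\beta(Q)=\beta_\mu(x_Q,10\ell(Q))$. Theorem \ref{t:DS} gives
\begin{equation}\label{e:SGL}
\sum_{Q\subset R}\beta(Q)^2\mu(Q)\lesssim\mu(R)\qquad\text{for }R\in\DD .
\end{equation}
Let $L_Q$ be a minimising plane for $\beta(Q)$, and let $\pi_Q$ be the orthogonal projection onto $L_Q$. Clearly $\beta(Q)\lesssim\beta(\widehat Q)$. If $Q'=\widehat Q$ or $Q'\sim Q$, we have the standard estimate
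\begin{equation}\label{e:tilt}
|\pi_Qz-\pi_{Q'}z|\lesssim(\beta(Q)+\beta(Q'))\,(\ell(Q)+\dist(z,Q)).
\end{equation}
Indeed, by regularity and Chebyshev's inequality, $Q$ contains $n+1$ points that span a simplex of $n$-volume $\approx\ell(Q)^n$ and lie within $C(\beta(Q)+\beta(Q'))\ell(Q)$ of both planes; see \cite[Chapter 5]{DS91}.

We choose $P_Q\in\PP$, with kernel parallel to $L_Q$, so that
\begin{equation}\label{e:transport}
\|P_Q-P_{\widehat Q}\|\lesssim\beta(\widehat Q)\qquad\text{for all }Q\in\DD .
\end{equation}
This is possible because the graph joining each cube to its parent has no cycles. We make an arbitrary choice at one vertex of each component, and propagate it along the edges by Lemma \ref{l:frames}(b) and \eqref{e:tilt}. Put
\[
\gamma(Q)=\sum_{Q'\sim Q}\big(\beta(Q')+\|P_Q-P_{Q'}\|\big).
\]

\begin{lemma}\label{l:gamma}
For every $R\in\DD$, $\sum_{Q\subset R}\gamma(Q)^2\mu(Q)\lesssim\mu(R)$.
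\end{lemma}

\begin{proof}
The terms $\beta(Q')$ are controlled by \eqref{e:SGL}. The pairs with $Q'\not\subset R$ are controlled by \eqref{e:edge}, since $\|P_Q-P_{Q'}\|\le2$. For $Q\subset R$, let $\theta(Q)$ be the sum of $\beta(\widehat T)$ over the proper descendants $T$ of $R$ such that $Q\in\edge(T)$. Let $Q\sim Q'$ both lie in $R$. Following the two chains up to their first common ancestor and using \eqref{e:transport}, we get $\|P_Q-P_{Q'}\|\lesssim\theta(Q)+\theta(Q')$. By Cauchy--Schwarz, \eqref{e:edge} and \eqref{e:SGL},
\[
\sum_{Q\subset R}\theta(Q)^2\mu(Q)\lesssim\sum_{T}\beta(\widehat T)^2\sum_{Q\in\edge(T)}\Big(\frac{\ell(T)}{\ell(Q)}\Big)^\eta\mu(Q)\lesssim\mu(R).\qedhere
\]
\end{proof}

\subsection{From uniform rectifiability to $\ve_f$}
Let $U_Q(z)=P_Q(z-\pi_Qz)$. This map is affine with linear part $P_Q$, and $|U_Q(z)|=\dist(z,L_Q)$. If $\dist(z,Q)\le\ell(Q)$ and $Q'\sim Q$, then \eqref{e:tilt} and \eqref{e:transport} give
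\begin{equation}\label{e:U}
|U_Q(z)-U_{\widehat Q}(z)|\lesssim\beta(\widehat Q)\ell(Q),\qquad|U_Q(z)-U_{Q'}(z)|\lesssim\gamma(Q)\ell(Q).
\end{equation}
For $z\notin E$, let $\xi(z)$ be a Borel choice of nearest point in $E$. Let $Q(z)$ be the cube containing $\xi(z)$ with $\ell(Q(z))/2<\dist(z,E)\le\ell(Q(z))$. Define
\[
U(z)=U_{Q(z)}(z)\ \text{ for }z\notin E,\qquad U=0\ \text{ on }E,\qquad f=G\circ U .
\]

Fix $x\in Q\in\DD$ and write $\ell=\ell(Q)$. Put
\[
w(z)=P_Q(z-x)=U_Q(z)-U_Q(x),\qquad D(z)=|f(z)-G(w(z))|.
\]
We need two elementary inequalities. For all $t,h>0$ and all balls $B$,
\begin{equation}\label{e:two}
\Big(\fint_{S(x,t)}D\Big)^2\lesssim\frac1t\fint_{S(x,t)}D^2|w|,\qquad
\int_{B\cap\{|U-w|\le h\}}D^2|w|\lesssim h^2r(B)^{d-1}.
\end{equation}
Suppose that $k\ge2$. The first follows from Cauchy--Schwarz and $\fint_{S(x,t)}|w|^{-1}\lesssim1/t$. The second follows from \eqref{e:G} and $\int_B|w|^{-1}\lesssim r(B)^{d-1}$. Suppose now that $k=1$, so that $D\in\{0,2\}$. If $\{D=2\}$ fills a proportion $p$ of the sphere, then $|w|\gtrsim pt$ on half of this set, which gives the first inequality. The second holds because, by \eqref{e:G}, the integrand vanishes where $|w|>h$.

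Let $\cT(Q)$ be the family of all descendants of the cubes $Q'\sim Q$, these cubes included. Let $B_T=\bar B(x_T,2\ell(T))$, and put
\[
h_0=\dist(x,L_Q)+\gamma(Q)\ell,\qquad h_T=\beta(T)\,(\ell(T)\,\ell)^{1/2}.
\]
Let $z\in B(x,\ell)\setminus E$. Then $|\xi(z)-x|<2\ell$ and $\ell(Q(z))\le\ell$, so $Q(z)$ descends from some $Q'\sim Q$. Every cube $T$ in the chain from $Q(z)$ to $Q'$ satisfies $\dist(z,T)\le\ell(T)$, and thus $z\in B_T$. Summing \eqref{e:U} along this chain gives
\[
|U(z)-w(z)|\lesssim h_0+\sum_Th_T\Big(\frac{\ell(T)}\ell\Big)^{1/2}\lesssim h_0+\max_Th_T .
\]
So either $|U(z)-w(z)|\le Ch_0$, or $|U(z)-w(z)|\le Ch_T$ for some $T\in\cT(Q)$ with $z\in B_T$. Since $|E|=0$, \eqref{e:two} yields
\begin{align*}
\int_{\ell/2}^\ell\ve_f(x,t)^2\,\frac{dt}t&\lesssim\frac1{\ell^{d+1}}\int_{B(x,\ell)}D^2|w|\\
&\lesssim\frac{\dist(x,L_Q)^2}{\ell^2}+\gamma(Q)^2+\sum_{T\in\cT(Q)}\beta(T)^2\Big(\frac{\ell(T)}\ell\Big)^d .
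\end{align*}
Integrate over $x\in Q$ and sum over $Q\subset R$. Each $T$ belongs to $\cT(Q)$ for boundedly many $Q$ of each size, and $\mu(Q)(\ell(T)/\ell(Q))^d\approx\mu(T)(\ell(T)/\ell(Q))^k$. Hence, by \eqref{e:SGL} and Lemma \ref{l:gamma},
\[
\int_R\EE_f(x,\ell(R))^2\,d\mu(x)\lesssim\sum_{Q\subset R}\gamma(Q)^2\mu(Q)+\sum_{T\in\cT(R)}\beta(T)^2\mu(T)\lesssim\mu(R).
\]
For any ball $B$, the set $E\cap B$ is covered by boundedly many cubes $R$ with $r(B)\le\ell(R)<2r(B)$. This completes the proof of (a).

\subsection{From rectifiability to $\ve_f$}
Let $E$ be a Borel $n$-rectifiable set. Up to an $\HH^n$-null set, it is a disjoint union of compact subsets $K_1,K_2,\dots$ of Lipschitz graphs. By (a), there are Borel maps $f_j:\R^d\to\bS^{k-1}$ with $\EE_{f_j}(x,1)<\infty$ for $\HH^n$-a.e.\ $x\in K_j$. Since $|K_j|=0$, we can choose open sets $N_j\supset K_j$ so small that
\[
\int_{N_j}|z-x|^{-d}\,dz\le2^{-j}\qquad\text{for all }x\in K_1\cup\dots\cup K_{j-1}.
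\]
Let $f(z)=f_j(z)$ if $j$ is the largest index with $z\in N_j$. If there is no such index, let $f(z)$ be a fixed unit vector.

Let $x\in K_i$, and let $p(t)$ be the proportion of $S(x,t)$ covered by $\bigcup_{j>i}N_j$. For small $t$ we have $S(x,t)\subset N_i$, and so $\ve_f(x,t)\le\ve_{f_i}(x,t)+2p(t)$. Moreover,
\[
\int_0^\infty p(t)^2\,\frac{dt}t\le\int_0^\infty p(t)\,\frac{dt}t\lesssim\sum_{j>i}\int_{N_j}|z-x|^{-d}\,dz\le1 .
\]
Thus $\EE_f(x,1)<\infty$ for $\HH^n$-a.e.\ $x\in E$. This completes the proof of Theorem \ref{t:codim}. \qed

\end{document}
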